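\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{definitions}{Definitions}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\K}{\mathbb K}
\newcommand{\F}{\mathbb F}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\p}{\mathfrak p}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ev}{\operatorname{ev}}

\begin{document}

\title[Rigidity of smooth models]{Rigidity of smooth models for algebraic $\Z^d$--actions}
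\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a hyperbolic diagonalizable action of $\Z^d$, $d\ge2$, by automorphisms of $\T^n$ without rank one factors. We show that every measurable equivariant map from it to an arbitrary $C^\infty$ action on a compact manifold is $C^\infty$ in the sense of Whitney outside sets of arbitrarily small measure. If the second action is real--analytic, the map is real--analytic on an open set of full measure. Hence the measurable structure alone forces every smooth model to have dimension at least $n$, to carry the Lyapunov exponents of the linear action and, in dimension $n$, to have an absolutely continuous measure. The method also applies to Weyl chamber flows, and it shows that an expansive mixing $\Z^d$--action on a compact abelian group has a smooth model only if the group is a torus. In particular, the invertible extension of $\times2,\times3$ has none.
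\end{abstract}

\maketitle

\section{Introduction; description of results}

Katok, Katok and Schmidt \cite{KKS} proved that a measurable conjugacy between two $\Z^d$--actions by toral automorphisms without rank one factors is affine. Their theorem has been extended to solenoids \cite{EL}, to homogeneous spaces \cite{KSp}, and to large classes of compact abelian groups \cite{KiS,Bh}. In all this work both actions are algebraic. To find out how much geometry the measurable structure really determines, one should allow the second action to be {\it any} action by diffeomorphisms of a compact manifold, with {\it any} invariant probability measure. We call it a {\it smooth model} of the first action if the two are measurably isomorphic.

For $d=1$ smooth models are abundant. Every ergodic transformation of finite entropy has one on $\T^2$ \cite{LT}, so a hyperbolic automorphism of $\T^n$ remembers neither $n$ nor its eigenvalues. We show that in higher rank a measurable isomorphism with a smooth action is automatically differentiable. In (i) and (ii) below the linear action on $\T^n$ is hyperbolic and diagonalizable and has no rank one factors.

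\begin{itemize}
\item[(i)] Every measurable equivariant map from $\T^n$ to a $C^\infty$ action is $C^\infty$ along almost every stable and unstable leaf, and $C^\infty$ in the sense of Whitney outside sets of arbitrarily small measure (Theorem \ref{thm:smooth}). Every smooth model has dimension at least $n$, its Lyapunov exponents include those of the linear action, and in dimension $n$ its measure is absolutely continuous (Corollary \ref{cor:models}).
\item[(ii)] A real--analytic model of dimension $n$ is analytically conjugate to the linear action on an open set of full measure. For totally irreducible actions the conjugacy is defined off a finite subset of $\T^n$ (Theorem \ref{thm:analytic}). This finite set cannot be dispensed with.
\item[(iii)] An expansive mixing action of $\Z^d$, $d\ge2$, by automorphisms of a compact abelian group has a smooth model if and only if the group is a torus (Theorem \ref{thm:nomodel}). The invertible extension of $\times2,\times3$ and Ledrappier's example do not even have nontrivial smooth factors.
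\item[(iv)] Every root is a Lyapunov exponent of every nontrivial smooth factor of a higher rank Weyl chamber flow (Theorem \ref{thm:weyl}).
\end{itemize}

Earlier rigidity theorems for nonlinear actions start from topological or infinitesimal information. Rodriguez Hertz and Wang \cite{RHW1} assume that an action on a torus or nilmanifold has an Anosov element. Kalinin and Katok \cite{KK} and Katok and Rodriguez Hertz \cite{KRH1} use a continuous semiconjugacy to a linear action whose exponents are simple and not proportional. The closest results to (i) concern $\Z^{n-1}$--actions on $n$--manifolds with positive entropy and exponents in general position. Their measures are absolutely continuous \cite{KKRH}, and they are isomorphic to algebraic actions by Whitney smooth maps \cite{KRH3}. We assume nothing about the dimension, the topology or the exponents of the smooth action; multiple, resonant, opposite and zero exponents are all allowed. In the real--analytic case (ii) also improves the conclusion of \cite{KRH3} to a genuine analytic conjugacy (Corollary \ref{cor:maxrank}). For analytic actions of higher rank lattices see \cite{KRH2,RHW2}.

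The first $\Z^2$--actions without smooth models whose elements have finite entropy were constructed by Katok and Thouvenot \cite{KT}. Their obstruction is the growth of orbit complexity, and it excludes Lipschitz actions on compact spaces of finite box dimension as well. It cannot give (iii), since the invertible extension of $\times2,\times3$ is such an action.

All four results come from Theorem \ref{thm:main}, which deals with one Lyapunov direction of the algebraic action. The difficulty is that a measurable map need not respect any invariant foliation, and that elements which are almost isometric on the algebraic side may have unbounded distortion on the smooth side. We first find, by an entropy count, random pairs of points which differ in the given direction and have images on a common unstable manifold. We then show that the almost isometric elements keep these images at bounded distance in probability. Finally, mixing makes the difference between the two points independent of their position, and this produces a finite--dimensional representation.

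Several ideas are borrowed. The use of almost isometric elements goes back to Katok and Spatzier \cite{KS}. The entropy count adapts arguments of Ma\~n\'e \cite{Mn} and of Ledrappier and Young \cite{LY}. The second step is a drift argument in the spirit of Ratner \cite{R} and of Benoist and Quint \cite{BQ}, with a stopping time controlled much as the time changes in \cite{KKRH,EM}. The finite--dimensional space of sections in the last step is modelled on the proof of Margulis superrigidity \cite{Mr}. Throughout we rely on the normal forms of Kalinin and Sadovskaya \cite{KSa}.

\section{Preliminaries}

\subsection{Smooth models and factors}
We write the group $\Lambda=\Z^d$ multiplicatively. Throughout, $\al$ is an action of $\Lambda$ by $C^\infty$ diffeomorphisms of a compact Riemannian manifold $M$ without boundary. The group $\Lambda$ also acts by homeomorphisms $x\mapsto ax$ on a Polish space $X$, preserving a Borel probability measure $m$. On groups and homogeneous spaces $m$ is always Haar measure.

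\begin{definitions}
A Borel map $\ph:X\to M$ is {\em equivariant} if $\ph(ax)=\al(a)\ph(x)$ for all $a\in\Lambda$ and almost all $x$. The action $\al$ with the measure $\mu=\ph_*m$ is then a {\em smooth factor} of $X$. It is a {\em smooth model} if $\ph$ is one--to--one on a set of full measure.
\end{definitions}

For actions by toral automorphisms we use the condition of \cite{KKS}, which is equivalent to the absence of rank one algebraic factors.

\medskip
$(\mathcal R)$: {\em Some subgroup of $\Lambda$ isomorphic to $\Z^2$ acts in a mixing way.}

\subsection{Lyapunov flows}\label{ss:flows}
Let $\K$ be $\R$, $\C$ or a non--archimedean local field.

\begin{definition}
A {\em Lyapunov flow} is a continuous $m$--preserving action $x\mapsto x+u$ of the additive group of $\K$ on $X$, together with a homomorphism $\zeta:\Lambda\to\K^\times$ such that
\[
a(x+u)=ax+\zeta(a)u .
\]
If $\K=\C$ we require that $\zeta$ is not real--valued.
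\end{definition}

The higher rank hypothesis on a Lyapunov flow is the following.

\medskip
$(\mathcal S)$: {\em There is an ergodic element $b\in\Lambda$ with $|\zeta(b)|>1$, and there is a sequence $a_j\in\Lambda$ such that $\zeta(a_j)\to1$ and $m(A\cap a_jB)\to m(A)m(B)$ for all Borel sets $A,B$.}
\medskip

The group $\K^\times$ is the product of $\R$ or $\Z$ with a compact group. By the pigeonhole principle every homomorphism $\Z^2\to\K^\times$ sends infinitely many elements into each neighbourhood of $1$. Hence the sequence $a_j$ exists whenever a subgroup isomorphic to $\Z^2$ is mixing.

Until the end of Section \ref{s:main} we fix a Lyapunov flow satisfying $(\mathcal S)$ and an equivariant map $\ph:X\to M$. We put $f=\al(b)$. The measure $\mu$ is ergodic for $f$.

\subsection{Normal forms and displacements}
Let $\chi_1,\dots,\chi_q$ be the positive Lyapunov exponents of $(f,\mu)$, with multiplicities, and let
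\[
W(z)=\Big\{z':\ \limsup_{k\to\infty}\tfrac1k\log\dist(f^{-k}z,f^{-k}z')<0\Big\}
\]
be the unstable manifold of $z$. We allow $q=0$, in which case $W(z)=\{z\}$ almost everywhere. Give the $i$-th coordinate of $\R^q$ the weight $\chi_i$. A polynomial map of $\R^q$ is {\it sub--resonance} if all monomials in its $i$-th component have weight at most $\chi_i$; constant terms are permitted. The next statement is \cite[Theorem 2.5 and Corollary 2.4]{KSa} for $f^{-1}$, written in measurable bases of the Oseledets spaces.

\begin{prop}\label{prop:nf}
There is a measurable family of injective $C^\infty$ immersions $\psi_z:\R^q\to M$, defined for $z$ in an $\al$--invariant set $M_0$ of full measure, such that $\psi_z(0)=z$, $\psi_z(\R^q)=W(z)$, and the maps
\[
\psi_{z'}^{-1}\circ\psi_z\quad(z'\in W(z)\cap M_0),\qquad
\psi_{\al(a)z}^{-1}\circ\al(a)\circ\psi_z\quad(a\in\Lambda)
\]
are sub--resonance polynomials.
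\end{prop}

Let $\mathcal P$ be the finite--dimensional space of polynomials on $\R^q$ of weight at most $\max\chi_i$, and let $J$ bound their degrees. This space contains the coordinates and is preserved by sub--resonance maps. Hence the space of functions $\mathcal P_z=\mathcal P\circ\psi_z^{-1}$ depends only on the leaf $W(z)$, and these spaces are permuted by $\al$. Put
\[
V_x=(\mathcal P_{\ph(x)}/\R)^*.
\]
Each $a\in\Lambda$ induces a linear isomorphism $a_*:V_x\to V_{ax}$, and the chart $\psi_{\ph(x)}$ identifies $V_x$ with $V=(\mathcal P/\R)^*$. If $\ph(x+u)\in W(\ph(x))$, then $V_{x+u}=V_x$, and we define the {\it displacement}
\[
\Delta(x,u)=\ev_{\ph(x+u)}-\ev_{\ph(x)}\in V_x,
\]
where $\ev$ denotes evaluation. Clearly
\begin{equation}\label{eq:cocycle}
\begin{aligned}
\Delta(x,u+u')&=\Delta(x,u)+\Delta(x+u,u'),\\
a_*\Delta(x,u)&=\Delta(ax,\zeta(a)u).
\end{aligned}
\end{equation}
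We also put $v(x,u)=\psi_{\ph(x)}^{-1}(\ph(x+u))$. In the chart, $\Delta=\ev_v-\ev_0$ is a polynomial function of $v$, and $v$ is a linear function of $\Delta$.

Every point $z$ of the leaf $W(\ph(x))$ defines a norm on $V_x$, as follows. Fix a continuous Euclidean norm on the bundle of $J$--jets of functions on $M$. For $p\in\mathcal P_{\ph(x)}$ take the least norm of a $J$--jet at $z$ which restricts on the leaf to the $J$--jet of $p-p(z)$. This is a norm on $\mathcal P_{\ph(x)}/\R$, and we denote the dual norm by $|\cdot|_z$. In the chart, the norm at $z=\psi_{\ph(x)}(v)$ depends continuously on $v$ and on the $J$--jet of $\psi_{\ph(x)}$ at $v$. For $z=\ph(x)$ we write $|\cdot|_x$.

\begin{lemma}\label{l:norms}
There are $K>1$, $\kappa>0$ and a second measurable family of norms $\|\cdot\|_x$ on $V_x$ such that, for almost every $x$ and all $\xi\in V_x$,
\[
K^{-1}|\xi|_x\le|b_*\xi|_{bx}\le K|\xi|_x,\qquad |\xi|_x\le\|\xi\|_x,\qquad
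\|b_*^{-1}\xi\|_{b^{-1}x}\le e^{-\kappa}\|\xi\|_x .
\]
\end{lemma}

\begin{proof}
The first estimate holds because $f^{\pm1}$ act boundedly on $J$--jets over the compact manifold $M$. Filter $\mathcal P_z/\R$ by the order of vanishing at $z$. The $i$-th quotient, $i\ge1$, embeds equivariantly into the $i$-th symmetric power of $(T_zW(z))^*$. The exponents of a bounded cocycle are those of the quotients of an invariant filtration. By Poincar\'e recurrence they are the same for any two measurable norms in which the cocycle is bounded. So the exponents of $b_*$ are nonempty sums of the $\chi_i$. For $0<\kappa<\min\chi_i$ the series $\|\xi\|_x=\sum_{k\ge0}e^{\kappa k}|b_*^{-k}\xi|_{b^{-k}x}$ converges and has the required properties.
\end{proof}

\subsection{Couplings}

\begin{definitions}
A {\em coupling} is a probability measure $\la$ on $X\times\K$ under which both $x$ and $x+u$ have distribution $m$. It is {\em trivial} if $u=0$ almost surely, and {\em admissible} if $\ph(x+u)\in W(\ph(x))$ almost surely. We denote by $\la_x$ the conditional distribution of $u$ given $x$.

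A sequence of admissible couplings has {\em tight displacements} if the variables $|\Delta(x,u)|_x$ are bounded in probability. Since $x$ has a fixed distribution, this is equivalent to tightness of the variables $v(x,u)$.
\end{definitions}

Admissibility is preserved by countable convex combinations, by the inversion $(x,u)\mapsto(x+u,-u)$, and by the maps $(x,u)\mapsto(ax,\zeta(a)u)$. We denote the image of $\la$ under the last map by $a\la$. It is also preserved by {\it composition}: choose $(x,u)$ according to $\la$, then $u'$ according to $\la'_{x+u}$, and take the distribution of $(x,u+u')$.

\begin{lemma}\label{l:limit}
Let couplings $\la_i$ converge weakly to $\la$, and let $F$ be a Borel map from $X$ to a Polish space.
\begin{enumerate}
\item The measure $\la$ is a coupling, and the distribution of $(x,u,F(x),F(x+u))$ under $\la_i$ converges to its distribution under $\la$.
\item If the $\la_i$ are admissible with tight displacements, then $\la$ is admissible, and the convergence in \textup{(1)} holds jointly with $v(x,u)$.
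\end{enumerate}
\end{lemma}

\begin{proof}
The map $(x,u)\mapsto x+u$ is continuous, so $\la$ is a coupling. The distributions in (1) are tight. Under any limit distribution of $(x,u,y,y')$, both $(x,y)$ and $(x+u,y')$ are distributed according to the lift of $m$ to the graph of $F$. Hence $y=F(x)$ and $y'=F(x+u)$, which proves (1).

For (2), add to $F$ the component $\psi_{\ph(x)}\in C(\R^q,M)$ and adjoin the tight variable $v$. The closed relation $\psi_{\ph(x)}(v)=\psi_{\ph(x+u)}(0)$ passes to every limit distribution. So $\la$ is admissible, and $v=v(x,u)$ in the limit.
\end{proof}

\section{Rigidity along a Lyapunov flow}\label{s:main}

\begin{theorem}\label{thm:main}
Suppose that a Lyapunov flow satisfies $(\mathcal S)$ and that $\ph:X\to M$ is equivariant. Then
\[
U=\{u\in\K:\ \ph(x+u)\in W(\ph(x))\text{ for almost every }x\}
\]
is a nonzero closed subgroup of $\K$, invariant under $\zeta(\Lambda)$.
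\begin{enumerate}
\item If $\K$ is $\R$ or $\C$, then $U=\K$. For almost every $x$ the map $u\mapsto\Delta(x,u)$ coincides almost everywhere with a real polynomial map of degree at most $\dim V$ which vanishes at $0$. In particular, $u\mapsto\ph(x+u)$ coincides almost everywhere with a $C^\infty$ map into $W(\ph(x))$.
\item If $\K$ is non--archimedean, then $\ph(x+u)=\ph(x)$ for every $u\in U$ and almost every $x$.
\end{enumerate}
\end{theorem}

\subsection{Existence of admissible couplings}
This subsection uses only the element $b$. Let $\chi=\min\chi_i$, or $\chi=1$ if $q=0$.

\begin{lemma}\label{l:shadow}
For every sufficiently small $\e>0$ there are a countable partition $Q$ of $M$ of finite entropy and a measurable function $C(z)<\infty$ with the following property. For almost every $z$, every $z'\in M$ and every $s\ge0$, if $Q(f^kz)=Q(f^kz')$ for $0\le k\le s$, then
\[
\dist(f^kz,f^kz')\le e^{-\chi(s-k)/2}+C(z)e^{2\e s}\dist(z,z'),\qquad 0\le k\le s .
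\]
\end{lemma}

\begin{proof}
Split $T_zM=E^+_z\oplus E^{\le0}_z$ according to the sign of the exponents. There is a Lyapunov norm $|\cdot|'$, equal to the maximum of the norms of the two components, in which $Df$ expands $E^+$ by at least $e^{\chi-\e}$ and has norm at most $e^\e$ on $E^{\le0}$. It satisfies $|w|\le|w|'\le\ell(z)|w|$ with $\ell(fz)\le e^\e\ell(z)$; see \cite[Section 3.5]{BP}.

Choose $\ell_0$ such that $P=\{\ell\le\ell_0\}$ has positive measure. Let $L>1$ be a Lipschitz constant of $f$, and let $c>0$ be small. Divide the set $P_i$ of points of $P$ with return time $i$ into $O((Le^\e)^{i\dim M})$ sets of diameter at most $c(Le^\e)^{-i}$. These sets and the rest of $M$ form $Q$. Its entropy is finite because $\sum i\mu(P_i)=1$.

Let $k_0$ be the first nonnegative time at which $z$ enters $P$. For $k\le k_0$ the assertion holds with $C(z)=\ell_0L^{k_0}$. For $k_0\le k\le s$, the last visit to $P$ up to time $k$ gives
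\[
\max\big(\ell(f^kz),\ell(f^{k+1}z)\big)\dist(f^kz,f^kz')\le c\ell_0 .
\]
Put $w_k=\exp_{f^kz}^{-1}(f^kz')$. Since $w_{k+1}=Df\,w_k+O(|w_k|^2)$, for small $c$ we have $|w_k|'\le1$ and $|w_{k+1}-Df\,w_k|'\le\e|w_k|'$.

Once the $E^+$--component of $w_k$ is the larger one, it remains so, and $|w_k|'$ grows by at least $e^{\chi/2}$ at each step. For these $k$ we get $|w_k|'\le e^{-\chi(s-k)/2}$. Before that time $|w_k|'$ grows by at most $e^\e+\e\le e^{2\e}$ at each step, so $|w_k|'\le C(z)e^{2\e s}\dist(z,z')$.
\end{proof}

\begin{prop}\label{prop:exist}
There is a nontrivial admissible coupling.
\end{prop}

\begin{proof}
Write $\theta=\zeta(b)$, and let $e^h>1$ be the factor by which $\theta$ multiplies Haar measure on $\K$. Let $B\subset\K$ be the half--open unit interval, the half--open unit square or the ring of integers, and let $I$ be the standard partition of $\K$ into translates of $B$. Take $\e$ and $Q$ from Lemma \ref{l:shadow}, with $6\e\dim M\le h$. For a large integer $T$ let $Q_T$ be a partition of $M$ into $O(e^{3\e T\dim M})$ sets of diameter at most $e^{-3\e T}$.

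Choose $x\in X$ according to $m$ and, independently, $t$ uniformly in $B$. Then $y=x+t$ has distribution $m$. Put
\[
\xi_k=\big(I(\theta^kt),\,Q(\ph(b^ky))\big),\qquad
\mathcal G_s=\sigma\big(x,\,Q_T(\ph(y)),\,\xi_0,\dots,\xi_s\big).
\]
We have $H(\xi_T\,|\,x)\ge H(I(\theta^Tt))\ge hT$, while
\[
H\big(Q_T(\ph(y)),\xi_0\,\big|\,x\big)\le hT/2+O(1).
\]
By the chain rule, for large $T$ there is $s=s(T)<T$ with
\begin{equation}\label{eq:entropy}
H(\xi_{s+1}\,|\,\mathcal G_s)\ge h/3 .
\end{equation}
Let $t'$ be a conditionally independent copy of $t$ given $\mathcal G_s$, and define $y'=x+t'$ and $\xi'_k$ accordingly. The distribution $\la_T$ of $(b^sy,\theta^s(t'-t))$ is a coupling. Its second coordinate lies in $B-B$, so along a subsequence $\la_T$ converges to a coupling $\la$.

The points $z=\ph(y)$ and $z'=\ph(y')$ have the same $Q$--names up to time $s$, and $\dist(z,z')\le e^{-3\e T}$. Fix $k\ge0$. Then
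\[
\dist(f^{s-k}z,f^{s-k}z')\le e^{-\chi k/2}+o(1)
\]
in probability as $T\to\infty$. This follows from Lemma \ref{l:shadow} if $k\le s$, and from the Lipschitz property of $f^{-1}$ if $k>s$. By Lemma \ref{l:limit}(1),
\[
\dist(f^{-k}\ph(x),f^{-k}\ph(x+u))\le e^{-\chi k/2}
\]
for all $k$ and $\la$--almost all $(x,u)$. Thus $\la$ is admissible.

Suppose that $\la$ is trivial. By Lemma \ref{l:limit}(1), the second components of $\xi_{s+1}$ and $\xi'_{s+1}$ agree with probability tending to $1$. So do the first components. Indeed, $\theta^{s+1}(t'-t)\to0$ in probability, and $\theta^{s+1}t$ lies within $\delta$ of another cell of $I$ with probability $O(\delta)$, uniformly in $s$. The first component takes a bounded number of values given $\mathcal G_s$, and the second has a fixed distribution of finite entropy. Hence Fano's inequality gives
\[
H(\xi_{s+1}\,|\,\mathcal G_s)=H(\xi_{s+1}\,|\,\mathcal G_s,\xi'_{s+1})\to0,
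\]
contrary to \eqref{eq:entropy}.
\end{proof}

\subsection{Almost isometric elements}
We now show that the elements $a_j$ act boundedly, in probability, on all displacements which actually occur.

\begin{lemma}\label{l:span}
There are an admissible coupling $\la^0$ and a measurable family of subspaces $D_x\subset V_x$ such that:
\begin{enumerate}
\item for almost every $x$, the support of the distribution of $\Delta(x,u)$ under $\la^0_x$ spans $D_x$;
\item $a_*D_x=D_{ax}$ for all $a\in\Lambda$ and almost every $x$;
\item for every admissible $\la$ we have $\Delta(x,u)\in D_x$ and $D_{x+u}=D_x$ $\la$--almost surely.
\end{enumerate}
\end{lemma}

\begin{proof}
Each admissible $\la$ defines subspaces $D^\la_x$ as in (1), and a convex combination with positive coefficients defines the sum of the subspaces. Hence some $\la^0$ maximizes $\int\dim D^\la_x\,dm$. Then $D=D^{\la^0}$ contains $D^\la$ almost everywhere, for every admissible $\la$. This gives the first half of (3), and the couplings $a^{\pm1}\la^0$ give (2).

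Compose $\la$ with $\la^0$. Almost surely $\Delta(x,u)$ and $\Delta(x,u+u')$ lie in $D_x$. By \eqref{eq:cocycle} so does $\Delta(x+u,u')$, and therefore $D_{x+u}\subset D_x$. The inverse of $\la$ gives the opposite inclusion.
\end{proof}

For $g\in\Lambda$ let $N(g,x)$ be the norm of the operator
\[
g_*:(D_x,\|\cdot\|_x)\longrightarrow(V_{gx},|\cdot|_{gx}).
\]
The two norms play different roles. The norm in the source is uniformly contracted by $b^{-1}$, and the norm in the target varies continuously along the leaf.

\begin{lemma}\label{l:count}
Let $a\in\Lambda$, $C\ge1$, and let $Y\subset X$ be a Borel set. The set of $x$ for which some $r\in\Z$ satisfies
\[
C^{-1}\le N(b^{-r}a,x)\le C\quad\text{and}\quad b^{-r}ax\in Y
\]
has measure at most $(1+2\kappa^{-1}\log C)\,m(Y)$.
\end{lemma}

\begin{proof}
Sum over $r$ and substitute $w=b^{-r}ax$. The measure is at most
\[
\int_Y\#\{r:\ C^{-1}\le N_r(w)\le C\}\,dm(w),\qquad N_r(w)=N(b^{-r}a,\,b^ra^{-1}w).
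\]
The operator defining $N_{r+1}(w)$ is the one defining $N_r(w)$ preceded by $b_*^{-1}$. Thus $N_{r+1}(w)\le e^{-\kappa}N_r(w)$, which bounds the integrand.
\end{proof}

\begin{prop}\label{prop:tight}
For every admissible coupling $\la$, the couplings $a_j\la$ have tight displacements.
\end{prop}

\begin{proof}
Since $|a_{j*}\Delta(x,u)|_{a_jx}\le N(a_j,x)\|\Delta(x,u)\|_x$, it suffices to show that the functions $N(a_j,\cdot)$ are bounded in probability. Suppose they are not. After passing to a subsequence, there are $p>0$ and $L_j\to\infty$, $L_j>1$, with
\[
m\{x:\ N(a_j,x)>L_j\}\ge2p .
\]

Let $D_x\ne0$. By Lemma \ref{l:span}(1), the integral $\int\min(1,|l(\Delta(x,u))|)\,d\la^0_x(u)$ is a positive continuous function of the unit functional $l\in D_x^*$. It is therefore bounded below. By the Hahn--Banach theorem, all sufficiently large $R$ have the following property. For every linear map $A$ from $(D_x,\|\cdot\|_x)$ to a normed space, the conditions
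\begin{equation}\label{eq:good}
\begin{gathered}
|u|\le R,\qquad R^{-1}\|A\|\le|A\Delta(x,u)|\le R\|A\|,\\
R^{-1}\|\cdot\|_x\le\|\cdot\|_{x+u}\le R\|\cdot\|_x
\end{gathered}
\end{equation}
hold with $\la^0_x$--probability at least $1/R$. Fix $R$ which has this property for all such $x$ outside a set of measure $p$.

If $N(a_j,x)>L_j$, let $r=r_j(x)$ be the least positive integer with $N(b^{-r}a_j,x)\le1$, and put $g=g_j(x)=b^{-r}a_j$. By Lemma \ref{l:norms} this integer exists, and
\begin{equation}\label{eq:stop}
K^{-1}\le N(g,x)\le1,\qquad r\ge\log L_j/\log K .
\end{equation}
Let $E_j$ be the set of $(x,u)$ for which $N(a_j,x)>L_j$ and \eqref{eq:good} holds with $A=g_*$. Then $\la^0(E_j)\ge p/R$. For $(x,u)\in E_j$ put
\[
w=gx,\qquad w'=g(x+u)=w+\zeta(g)u,\qquad v=v(w,\zeta(g)u).
\]
We shall place $w$, $v$ and $w'$, in this order, in compact sets which do not depend on $j$.

By Lusin's theorem there are compact sets $G\subset X$ of measure arbitrarily close to $1$ on which $x\mapsto\psi_{\ph(x)}\in C^\infty(\R^q,M)$ is continuous. By \eqref{eq:stop} and Lemma \ref{l:count} we can fix $G$ so that, for every $j$, the part of $E_j$ where $w\notin G$ has measure at most $p/(3R)$.

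Suppose that $w\in G$. By \eqref{eq:good} and \eqref{eq:stop},
\[
(KR)^{-1}\le|\ev_v-\ev_0|_w\le R .
\]
The norms $|\cdot|_w$, $w\in G$, are uniformly equivalent in the charts. So $v$ lies in a fixed compact set $Z\subset\R^q\setminus\{0\}$. Now $\ph(w')=\psi_{\ph(w)}(v)$, and the norm at this point depends continuously on $(w,v)\in G\times Z$. Hence $|\cdot|_{w'}$ and $|\cdot|_w$ differ by at most a fixed factor $C_1$. The norms at $x$ and $x+u$ differ by at most the factor $R$. Moreover $D_{x+u}=D_x$, and $g_*$ is the same linear map at both points. Consequently
\[
(KRC_1)^{-1}\le N(g,x+u)\le RC_1 .
\]

The point $x+u$ also has distribution $m$, so Lemma \ref{l:count} now applies to it. We obtain a compact set $G'$ on which $\ph$ is continuous such that, for every $j$, the part of $E_j$ where $w\in G$ and $w'\notin G'$ has measure at most $p/(3R)$.

Thus for every $j$ there are $w_j\in G$, $v_j\in Z$ and $w_j'=w_j+u_j\in G'$ with
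\[
\ph(w'_j)=\psi_{\ph(w_j)}(v_j),\qquad |u_j|\le R\,|\zeta(a_j)|\,|\zeta(b)|^{-\log L_j/\log K}\to0 .
\]
Along a subsequence, $w_j$ and $w'_j$ converge to one point $w\in G\cap G'$, and $v_j\to v\ne0$. Then $\psi_{\ph(w)}(v)=\ph(w)=\psi_{\ph(w)}(0)$, which contradicts the injectivity of $\psi_{\ph(w)}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Clearly $U$ is a subgroup invariant under $\zeta(\Lambda)$.

\smallskip
{\it The group $U$ is nonzero.} Let $\la$ be a nontrivial admissible coupling, and let $\nu\neq\delta_0$ be the distribution of $u$. Let $F$ on $X$ and $F'$ on $\K$ be bounded and continuous. By $(\mathcal S)$,
\begin{align*}
\int F(a_jx)F'(\zeta(a_j)u)\,d\la&=\int F(a_jx)\Big(\int F'\,d\la_x\Big)dm+o(1)\\
&\longrightarrow\int F\,dm\int F'\,d\nu .
\end{align*}
So $a_j\la\to m\times\nu$. By Proposition \ref{prop:tight} and Lemma \ref{l:limit}(2) the coupling $m\times\nu$ is admissible. This means that $\nu(U)=1$.

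\smallskip
{\it A finite--dimensional space of sections.} For $u\in U$ put $\sigma_u(x)=\Delta(x,u)$. Let $\Sigma$ be the real linear span of these sections, taken modulo null sets. Lemma \ref{l:limit}(2), applied to the couplings $m\times\delta_{u_i}$, gives the following.

\smallskip
$(*)$ {\em If $u_i\in U$, $u_i\to u$, and the sections $\sigma_{u_i}$ are bounded in probability, then $u\in U$ and $\sigma_{u_i}\to\sigma_u$ in measure.}
\smallskip

\noindent For the last assertion one takes $F=v(\cdot,u)$ in the lemma.

Define $(T_a\sigma)(x)=a_*\sigma(a^{-1}x)$, so that $T_a\sigma_u=\sigma_{\zeta(a)u}$. By Proposition \ref{prop:tight} and $(*)$, we have $T_{a_j}\sigma\to\sigma$ in measure for every $\sigma\in\Sigma$.

We claim that linearly independent elements of $\Sigma$ are linearly independent at almost every point. Suppose that $\sigma^1,\dots,\sigma^k$, $k\ge0$, are independent almost everywhere, and let $\sigma\in\Sigma$. Let $Y$ be the set where $\sigma^1,\dots,\sigma^k,\sigma$ are independent. Their images under $T_{a_j}$ are independent exactly on $a_jY$. Independence is an open condition, so $m(Y\cap a_jY)\to m(Y)$. By $(\mathcal S)$, $m(Y)$ is $0$ or $1$. If it is $0$, then $\sigma=\sum c_i(x)\sigma^i$, and applying $T_{a_j}$ shows that $c_i\circ a_j^{-1}\to c_i$ in measure. By $(\mathcal S)$ the $c_i$ are constant. The claim follows by induction.

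Hence $\dim\Sigma\le\dim V$, and convergence in measure defines the usual topology on $\Sigma$. Fix a norm on $\Sigma$. By Lemma \ref{l:norms}, $T_b^{-k}\to0$ on $\Sigma$ as $k\to\infty$.

\smallskip
{\it Continuity.} Suppose that $u_i\to0$ in $U$ while $\|\sigma_{u_i}\|\ge\delta>0$. Let $k_i\ge0$ be the largest integer with $\|T_b^{-k_i}\sigma_{u_i}\|\ge\delta$, and put $u_i'=\zeta(b)^{-k_i}u_i$. Then $u'_i\to0$ and $\delta\le\|\sigma_{u'_i}\|\le\delta\|T_b\|$, contrary to $(*)$. So $u\mapsto\sigma_u$ is continuous at $0$.

For $u\in U$ define $(\pi(u)\sigma)(x)=\sigma_u(x)+\sigma(x+u)$. By \eqref{eq:cocycle}, $\pi(u)\sigma_{u'}=\sigma_{u+u'}$. Thus $\pi$ is a homomorphism from $U$ to the affine group of $\Sigma$, and
\begin{equation}\label{eq:conj}
\pi(\zeta(b)u)=T_b\,\pi(u)\,T_b^{-1}.
\end{equation}
Let $u_i\in U$ converge in $\K$. For a large fixed $l$, the sections $\sigma_{u_i}=\pi(u_l)\sigma_{u_i-u_l}$, $i\ge l$, are bounded. Now $(*)$ shows that $U$ is closed and that $u\mapsto\sigma_u$ is continuous. So $\pi$ is continuous as well.

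\smallskip
{\it Conclusion.} Let $\K$ be non--archimedean. A Lie group has no small subgroups, so the kernel of $\pi$ is open in $U$. By \eqref{eq:conj} it is invariant under $\zeta(b)$, and hence it equals $U$. Thus $\sigma_u=0$ for all $u\in U$, which is (2).

Let $\K$ be $\R$ or $\C$. The identity component of $U$ is open in $U$ and invariant under $\zeta(b)$, so it equals $U$. Thus $U$ is a nonzero real subspace invariant under $\zeta(\Lambda)$, that is, $U=\K$. By \eqref{eq:conj}, $\pi(u)$ is conjugate to elements arbitrarily close to the identity, so it is unipotent. Therefore $\pi(u)$ is the exponential of a nilpotent matrix of size $\dim\Sigma+1$ which depends $\R$--linearly on $u$. It follows that $\sigma_u=\pi(u)0$ is a polynomial in $u$ of degree at most $\dim V$. Fubini's theorem gives (1), since $\ph(x+u)=\psi_{\ph(x)}(v(x,u))$ and $v$ is linear in $\Delta$. \qed

\section{Rigidity of smooth models and factors on the torus}\label{s:torus}

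In this section $\Lambda$ acts on $X=\T^n$ by automorphisms. We assume that the action satisfies $(\mathcal R)$, is diagonalizable over $\C$, and contains a hyperbolic element $b$. Let $\R^n=E^u\oplus E^s$ be the splitting for $b$. Irreducible actions are always diagonalizable.

\subsection{Smooth actions}

\begin{theorem}\label{thm:smooth}
Let $\al$ be a $C^\infty$ action of $\Lambda$ on a compact manifold $M$, and let $\ph:\T^n\to M$ be a measurable equivariant map.
\begin{enumerate}
\item For almost every $x$, the restrictions of $\ph$ to $x+E^u$ and $x+E^s$ coincide almost everywhere with $C^\infty$ maps into the unstable and the stable manifold of $\ph(x)$.
\item For every $\e>0$ there are a compact set $F\subset\T^n$ with $m(F)>1-\e$ and a $C^\infty$ map $\Phi$ from a neighbourhood of $F$ to $M$ such that $\Phi=\ph$ on $F$.
\end{enumerate}
\end{theorem}

The passage from (1) to (2) is a statement of the type of Journ\'e's lemma \cite{J,Ll}. We give a proof which also covers the analytic case, where the statement is of the type of the cross theorem of Bernstein and Siciak \cite{Si}.

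Fix linear coordinates on $E^u$ and $E^s$, and let $Q(x,r)$ be the cube with centre $x$ and side $2r$. We write $\|\cdot\|_S$ for the $L^2$--norm with respect to normalized Lebesgue measure on $S$. Let $S\subset Q(x,r)$ have relative measure at least $1/4$, and let $P$ be a polynomial of degree at most $k$. The Remez inequality \cite{BG}, combined with the inequalities of Chebyshev and Bernstein, gives
\begin{equation}\label{eq:remez}
\sup\{|P(y)|:\ y\in\C^n,\ |y-x|_\infty\le2r\}\le C_0^{k+1}\|P\|_S ,
\end{equation}
where $C_0$ depends only on $n$.

\begin{lemma}\label{l:cross}
Let $A\subset E^u$ and $B\subset E^s$ be bounded sets of positive measure, and let $g$ be a bounded measurable function on $S=A\times B$. Suppose that on almost every slice $A\times\{t\}$ and $\{s\}\times B$ the function $g$ is almost everywhere within $\eta$ of a polynomial of degree at most $k$. Then $\|g-P\|_S\le2\eta$ for some polynomial $P$ of degree at most $2k$.
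\end{lemma}

\begin{proof}
Let $\Pi$ and $\Pi'$ be the orthogonal projections onto polynomials of degree at most $k$ in $L^2(A)$ and $L^2(B)$, acting on the respective variables. Put $P=\Pi\Pi'g$. Then $\|g-P\|_S\le\|g-\Pi g\|_S+\|\Pi(g-\Pi'g)\|_S\le2\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
The space $E^u$ is a direct sum of invariant lines and planes on which $\Lambda$ acts by a real or a non--real character. Translations along each of them form a Lyapunov flow, and by Section \ref{ss:flows} this flow satisfies $(\mathcal S)$ with the given element $b$. By Theorem \ref{thm:main} and \eqref{eq:cocycle}, for almost every $x$ the function $\Delta(x,\cdot)$ is defined almost everywhere on $E^u$, and it is a polynomial of bounded degree on almost every coset of each summand. Interpolation at typical nodes shows that it coincides almost everywhere with a polynomial. The same argument applies to $b^{-1}$ and $E^s$. This proves (1).

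For (2), embed $M$ in a Euclidean space and lift $\ph$ to $\R^n$. It suffices to work in a cube $I^u\times I^s$. Fix $k\ge1$. Let $A$ be the set of $s\in I^u$ for which the smooth version of $\ph(s,\cdot)$ has $C^{k+1}$--norm at most $R$ on $I^s$, and define $B\subset I^s$ symmetrically. For large $R$ the set $S=A\times B$ fills almost all of the cube. By the density theorem and Egorov's theorem there are $r_0>0$ and a compact set $F_k\subset S$ of almost full measure with the following property. For $x\in F_k$ and $r\le r_0$, the cube $Q(x,r)$ lies in $I^u\times I^s$, and $S$ fills at least a quarter of it.

By Taylor's formula and Lemma \ref{l:cross} there are polynomials $P_{x,r}$ of degree at most $2k$ with
\[
\|\ph-P_{x,r}\|_{S\cap Q(x,r)}=O(r^{k+1}).
\]
Let $r$ run through the numbers $2^{-i}r_0$. If $x,y\in F_k$ and $|x-y|_\infty\le r/2$, then \eqref{eq:remez} and Cauchy's estimates give
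\begin{equation}\label{eq:compare}
\partial^\beta(P_{x,r}-P_{y,r/2})=O(r^{k+1-|\beta|})\quad\text{on }Q(y,r/2).
\end{equation}
Take $y=x$ and sum over the scales. For $|\beta|\le k$ we find limits $\ph_\beta(x)$ with
\[
\partial^\beta P_{x,r}(x)=\ph_\beta(x)+O(r^{k+1-|\beta|}).
\]
We also find that the derivatives of $P_{x,r}$ of order $k+1$ are $O(\log(1/r))$ on $Q(x,r)$. At Lebesgue points $\ph_0=\ph$. Now let $r/4<|x-y|_\infty\le r/2$. By \eqref{eq:compare} and Taylor's formula for $P_{x,r}$,
\[
\ph_\beta(y)=\sum_{|\gamma|\le k-|\beta|}\ph_{\beta+\gamma}(x)\frac{(y-x)^\gamma}{\gamma!}+O\big(r^{k+1-|\beta|}\log(1/r)\big).
\]
By Whitney's extension theorem, $\ph$ agrees almost everywhere on $F_k$ with a $C^k$ function $\Phi_k$.

Choose the $F_k$ so that their intersection has almost full measure. Choose in it a compact set $F$ of almost full measure on which $\ph=\Phi_k$ for all $k$, and which equals the support of $m|_F$. The common derivatives of the $\Phi_k$ agree at density points of $F$, and hence on $F$. They form a $C^\infty$ Whitney jet. Its extension, followed by a tubular retraction onto $M$, is the required map $\Phi$.
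\end{proof}

We call $\ph$ {\it nondegenerate} if it is not invariant, mod $0$, under translations by a subtorus of positive dimension. Isomorphisms and finite--to--one maps are nondegenerate. So is every nonconstant equivariant map from an irreducible action, since the translations which preserve $\ph$ form a closed invariant subgroup.

\begin{corollary}\label{cor:models}
Let $(M,\al,\mu)$ be a smooth model of the action on $\T^n$ or, more generally, a smooth factor defined by a nondegenerate map $\ph$. Then $\dim M\ge n$, and the Lyapunov exponents of the linear action occur, with at least the same multiplicities, among those of $(\al,\mu)$. If $\dim M=n$, then $\mu$ is absolutely continuous.
\end{corollary}

\begin{proof}
Put $D\ph=D\Phi$ at density points of the sets $F$ in Theorem \ref{thm:smooth}. This defines $D\ph$ almost everywhere, independently of $\Phi$, and
\begin{equation}\label{eq:deriv}
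D\al(a)\,D\ph(x)=D\ph(ax)\,a .
\end{equation}
So the kernels $L_x$ of $D\ph(x)$ satisfy $L_{ax}=aL_x$. Regard $L_x$ as a point of the projective space of an exterior power of $\R^n$. It is recurrent under $b$, so it lies in a sum of eigenspaces whose eigenvalues have the same modulus. By ergodicity this modulus is constant. On the corresponding projective subspace $b$ is an isometry of a suitable metric. Since $b\times b$ is ergodic, $\dist(L_x,L_{x'})$ is constant almost everywhere, and hence zero. Thus $L_x$ is a fixed invariant subspace $L$.

By Theorem \ref{thm:smooth}(1), on almost every coset of $L\cap E^u$ or $L\cap E^s$ the map $\ph$ coincides with a smooth map whose derivative vanishes almost everywhere. So $\ph$ is invariant under $L$, and $L=0$ by nondegeneracy. Hence $D\ph$ is injective and $\dim M\ge n$.

By \eqref{eq:deriv} and Poincar\'e recurrence, $D\ph(x)$ maps each Lyapunov subspace of the linear action into the Oseledets space with the same exponent. If $\dim M=n$, then $\Phi$ is a local diffeomorphism at almost every point of $F$, so $\mu$ is absolutely continuous.
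\end{proof}

\subsection{Real--analytic actions}
An action is {\it totally irreducible} if its restriction to every subgroup of finite index is irreducible.

\begin{theorem}\label{thm:analytic}
Suppose that $M$ and $\al$ are real--analytic. Then every measurable equivariant map $\ph:\T^n\to M$ coincides almost everywhere with a real--analytic map defined on an open invariant set $\Omega$ of full measure. If $\ph$ is nondegenerate, $\Omega$ can be chosen so that this map is an immersion. If moreover $\ph$ is an isomorphism and $\dim M=n$, the immersion is a diffeomorphism onto an open subset of $M$. For a totally irreducible action, $\T^n\setminus\Omega$ is finite.
\end{theorem}

\begin{lemma}\label{l:analytic}
In this situation the maps in Theorem \ref{thm:smooth}\textup{(1)} are real--analytic.
\end{lemma}

\begin{proof}
Let $\gamma_x$ be the smooth version of $u\mapsto\ph(x+u)$ on $E^u$, and let $\theta=b|_{E^u}$. Then $\gamma_{bx}\circ\theta=f\circ\gamma_x$. Choose a norm on $E^u\otimes\C$ with $\|\theta^{-1}\|\le e^{-\tau}$, $\tau>0$. Embed $M$ analytically in some $\R^l$. Extend $f$ holomorphically to the $\delta$--neighbourhood of $M$ in $\C^l$, where it is bounded and has a Lipschitz constant $L>1$. Fix $k$ with $e^{\tau(k+1)/2}\ge2L$.

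Let $R(x)$ be the least $R\ge1$ such that $\|D^i\gamma_x(u)\|\le R^i$ for $1\le i\le k+1$ and $|u|\le1/R$. By the chain rule for $f^{\pm1}$, the function $\log R(bx)-\log R(x)$ is bounded. Put $x_j=b^{-j}x$. By the ergodic theorem $j^{-1}\log R(x_j)$ converges almost everywhere, and the limit is $0$ because it is $0$ in measure. Hence $R(x_j)=O(e^{\tau j/2})$. From now on constants may depend on $x$.

Let $P_j$ be the Taylor polynomial of $\gamma_{x_j}$ of degree $k$ at $0$. On a complex ball of radius $c/R(x_j)$, both $P_j$ and $P_{j+1}\circ\theta^{-1}$ take values within $\delta/2$ of $M$. On this ball $f\circ P_{j+1}\circ\theta^{-1}-P_j$ is bounded and holomorphic, and its $k$--jet at $0$ vanishes. Put $p_j=P_j\circ\theta^{-j}$. For small $r$, the Schwarz lemma gives
\[
|f\circ p_{j+1}-p_j|\le Cr(2L)^{-j}
\]
on the complex ball $|u|\le r$, with $C$ independent of $r$ and $j$. Take $r$ with $2Cr<\delta/2$. Downward induction on $i$ shows that $f^{j-i}\circ p_j$ is defined and lies within $2Cr(2L)^{-i}$ of $p_i$, for $0\le i\le j$. Therefore the maps $f^j\circ p_j$ are holomorphic on the ball, and
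\[
|f^{j+1}\circ p_{j+1}-f^j\circ p_j|\le Cr2^{-j}.
\]
So they converge to a holomorphic map. For real $u$, Taylor's formula gives $|p_j(u)-\gamma_{x_j}(\theta^{-j}u)|\le Cr(2L)^{-j}$, so the limit is $\gamma_x(u)$.

Thus $\gamma_x$ is analytic on a ball of radius $r(x)>0$. Since $\gamma_x=f^j\circ\gamma_{x_j}\circ\theta^{-j}$, Poincar\'e recurrence shows that it is analytic on all of $E^u$. The stable case is symmetric.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:analytic}]
We work in a cube $I^u\times I^s$ as before. Let $A$ be the set of $s$ for which $\ph(s,\cdot)$ extends holomorphically, with bound $R$, to the complex $1/R$--neighbourhood of $I^s$. Define $B$ symmetrically, and put $S=A\times B$. By Lemma \ref{l:analytic}, almost every $x$ is a density point of $S$ for some $R$.

For small $r$, the set $S$ fills at least a quarter of $Q=Q(x,r)$. Cauchy's estimates and Lemma \ref{l:cross} give polynomials $P_k$ of degree at most $2k$ with
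\[
\|\ph-P_k\|_{S\cap Q}\le C(Cr)^k,
\]
where $C$ is independent of $r$ and $k$. Choose $r$ with $CrC_0^2<1$. By \eqref{eq:remez}, the $P_k$ converge uniformly on a complex neighbourhood of $Q$. The limit $\Phi$ is analytic and equals $\ph$ almost everywhere on $S\cap Q$. By Lemma \ref{l:analytic} and the identity theorem, this equality extends first to almost every $E^u$--slice of $Q$ over $B$, and then to almost every $E^s$--slice of $Q$. So $\Phi=\ph$ almost everywhere on $Q$, and $\Phi(Q)\subset M$.

Let $\Omega$ be the set of points near which $\ph$ has an analytic version. It is open and invariant and has full measure. If $\ph$ is nondegenerate, the proof of Corollary \ref{cor:models} shows that the same is true of the subset where this version is an immersion. A local diffeomorphism which is one--to--one on a set of full measure is one--to--one. Finally, by Berend's theorem \cite{Be}, all proper closed invariant sets are finite for a totally irreducible action which contains a hyperbolic element and is not virtually cyclic.
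\end{proof}

Let $\Z^{n-1}$, $n\ge3$, act on a compact $n$--manifold and preserve an ergodic measure. Suppose that the Lyapunov exponents are in general position and that some element has positive entropy. By \cite[Theorem 1]{KRH3}, a subgroup of finite index has finitely many ergodic components, each measurably isomorphic to an affine Cartan action on $\T^n$ or on $\T^n/\{\pm1\}$.

\begin{corollary}\label{cor:maxrank}
If such an action is real--analytic, then each of these isomorphisms coincides almost everywhere with a real--analytic diffeomorphism between an open subset of the manifold and the complement of a finite set in $\T^n$ or $\T^n/\{\pm1\}$.
\end{corollary}

\begin{proof}
After passing to a further subgroup of finite index, the affine action lifts to $\T^n$ and has a fixed point, so we may take it to be linear. Cartan actions satisfy the hypotheses of this section and are totally irreducible \cite[Section 4.1]{KKS}. The resulting map $\T^n\to M$ is at most two--to--one. By Theorem \ref{thm:analytic} it is an analytic local diffeomorphism off a finite set. In the second case it descends to the quotient, from which we also remove the singular points. Being one--to--one almost everywhere, it is one--to--one.
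\end{proof}

\section{Examples}

\subsection{Actions without smooth models}

\begin{theorem}\label{thm:nomodel}
An expansive mixing action of $\Z^d$, $d\ge2$, by automorphisms of a compact abelian group $X$ has a smooth model if and only if $X$ is a finite--dimensional torus.
\end{theorem}

\begin{proof}
An action on a torus is its own model. Suppose that $X$ is not a torus and that $\ph:X\to M$ defines a smooth model. By expansiveness, the dual group $\hat X$ is a finitely generated module over $R_d=\Z[t_1^{\pm1},\dots,t_d^{\pm1}]$ \cite{Sch}. It is not finitely generated as a group. Otherwise $X$ would be a finite extension of a torus, and mixing would force it to be connected. By a prime filtration of $\hat X$, there is a minimal prime $\p$ in its support for which $R_d/\p$ is not finitely generated as a group. Let $\F$ be the field of fractions of $R_d/\p$.

Minimal primes are associated primes, so $R_d/\p$ embeds in $\hat X$. All elements of the action have finite entropy, since diffeomorphisms of $M$ do. In characteristic $0$ the images of the $t_i$ in $\F$ are therefore algebraic, for otherwise a generator would have the shift on $\T^\Z$ as a factor. In characteristic $p$ no two of them are algebraically independent, for otherwise a generator would have a shift on $\F_p^{\Z^2}$ as a factor. So $\F$ is a global field. If all $t_i$ were units at all non--archimedean places, $R_d/\p$ would lie in the ring of integers or in the field of constants. Both are finitely generated groups. Hence there are a non--archimedean completion $\K$ of $\F$ and an element $b\in\Lambda$ with $|\zeta(b)|>1$. Here $\zeta(a)\in\K$ is the image of the monomial corresponding to $a$.

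The ring $R_d/\p$ is dense in $\K$. To see this, put $c=\zeta(b)^{-1}$. In characteristic $p$ its closure contains $\F_p((c))$. In characteristic $0$ its closure contains $\Q_p$, because $c^k\in p\Z_p[c]$ for large $k$. In both cases $\K$ is a finite extension of this subfield. So the closure is a field, and it contains $\F$.

Since $\hat X\otimes_{R_d}\F\ne0$, there is a nonzero $R_d$--linear map $l:\hat X\to\F$. Its image is dense in $\K$. Fix a nontrivial additive character $\omega$ of $\K$, and define $\iota:\K\to X$ by
\[
\langle\iota(u),\xi\rangle=\omega(u\,l(\xi)),\qquad\xi\in\hat X .
\]
This is a continuous injective homomorphism, and $a\,\iota(u)=\iota(\zeta(a)u)$. Translations by $\iota(\K)$ form a Lyapunov flow, which satisfies $(\mathcal S)$ because the action is mixing. By Theorem \ref{thm:main}(2), $\ph$ is invariant under the infinite group $\iota(U)$. So it is not one--to--one on any set of full measure.
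\end{proof}

\noindent{\bf Example 1a.} Let $\Z^2$ act on the dual $X$ of $\Z[1/6]$ by multiplication by $2$ and by $3$. This is the invertible extension of Furstenberg's action on the circle. The last paragraph of the proof, with $\K=\Q_2$, applies to any equivariant map $\ph:X\to M$. It shows that the translations preserving $\ph$ form an infinite closed invariant subgroup. All proper closed invariant subgroups of $X$ are finite, since all nonzero ideals of $\Z[1/6]$ have finite index. Hence every measurable equivariant map from $X$ to a $C^\infty$ action on a compact manifold is constant.

\medskip
\noindent{\bf Example 1b.} The same holds for Ledrappier's example, which is dual to $\F_2[t_1^{\pm1},t_2^{\pm1}]/(1+t_1+t_2)$. Here one takes $\K=\F_2((t_1))$.

\subsection{Weyl chamber flows}
Let $G$ be a connected simple Lie group with finite centre and real rank $d\ge2$. Let $\Gamma\subset G$ be a lattice, and let $A\cong\R^d$ be a maximal connected $\R$--split abelian subgroup, acting on $G/\Gamma$ by left translations.

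\begin{theorem}\label{thm:weyl}
Let $\ph$ be a nonconstant measurable equivariant map from $G/\Gamma$ to a $C^\infty$ action $\al$ of $A$ on a compact manifold $M$. Then $\ph$ is $C^\infty$, mod $0$, along almost every orbit of each one--parameter root subgroup, and every root is a Lyapunov exponent of $(\al,\ph_*m)$. If $G$ is split, then $\dim M\ge\dim G$.
\end{theorem}

\begin{proof}
Let $\Lambda$ be a lattice in $A$, and let $Y\ne0$ be a root vector for a root $\beta$. Then $x+u=\exp(uY)x$ is a Lyapunov flow with $\zeta=e^\beta$. It satisfies $(\mathcal S)$ by the Howe--Moore theorem, so Theorem \ref{thm:main} gives the first assertion.

Let $w(x)$ be the derivative of $\ph$ along this flow. The flow is ergodic and $\ph$ is nonconstant, so $w$ does not vanish almost everywhere. The identity $D\al(a)w(x)=\zeta(a)w(ax)$ and Poincar\'e recurrence show that $\beta$ is an exponent.

The group $A$ is abelian and acts ergodically, so almost all points of $M$ have the same stabilizer. It is trivial, because all nontrivial elements of $A$ are ergodic on $G/\Gamma$. Hence the orbit directions contribute $d$ zero exponents. For split $G$, the number of roots plus $d$ equals $\dim G$.
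\end{proof}

\noindent{\bf Example 2.} For $n\ge3$, the action of the positive diagonal group on $SL(n,\R)/\Gamma$ has no nontrivial smooth factor of dimension less than $n^2-1$. If $\Gamma$ is cocompact, this bound is attained.

\subsection{The exceptional set}
\noindent{\bf Example 3.} Following Katok and Lewis \cite{KL}, blow up the origin of $\T^n$ to a copy of $\R P^{n-1}$. A linear action lifts to a real--analytic action on the resulting manifold, and the inverse of the blow--down map makes this action a smooth model. This isomorphism has no version which is continuous at the origin. So the finite set in Theorem \ref{thm:analytic} cannot be omitted, and Theorem \ref{thm:smooth} cannot be improved to smoothness on the whole torus.

\begin{remark}
We do not know whether, for $C^\infty$ actions, $\ph$ is always smooth on an open set. For linear actions with Jordan blocks, Theorem \ref{thm:main} gives smoothness only along the eigendirections.
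\end{remark}

\end{document}
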